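# The noise threshold for broadcasting on bounded-degree DAGs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bit is sent through a layered directed acyclic graph with indegree at most $d$ and layers of subexponential size. Each edge flips its bit with probability $\delta$, and each vertex applies an arbitrary Boolean function. Evans and Schulman showed that the bit is lost if $(1-2\delta)^2d<1$. Makur, Mossel and Polyanskiy showed that majority gates on a random graph preserve it if $(1-2\delta)^2d>\pi/2+o(1)$. We close this gap: over all graphs, gates and decoders, the critical value tends to $\pi/2$ as $d\to\infty$. We also show that the Evans–Schulman bound is not tight for any $d\ge2$. Finally, we prove the conjecture of Makur, Mossel and Polyanskiy that no choice of gates beats the majority threshold $1/6$ on random DAGs of indegree three, together with its analogues for every odd $d$ and for $d=2$.

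## 1. Introduction

### The problem

A *network* has finite layers $V_0,V_1,\dots$ of sizes $L_0,L_1,\dots$. The layer $V_0$ is a single source holding a bit in $\{\pm1\}$. For $t\ge1$, each vertex $k\in V_t$ has between $1$ and $d$ distinct parents in $V_{t-1}$, and a Boolean gate $f_k$. Each edge independently flips the bit it carries with probability $\delta\in(0,\frac12)$. The value $X_k$ is $f_k$ applied to the bits received. Outdegrees, wiring and gates are otherwise arbitrary. This is the model of Makur, Mossel and Polyanskiy [7].

Put $\theta=1-2\delta$ and $X^t=(X_k)_{k\in V_t}$. Let $\tau_t$ be the total variation distance between the laws of $X^t$ for the two values of the source. The network *broadcasts* if $\tau_t\not\to0$.

For every $\theta>0$, a tree with large enough branching number broadcasts [1]. The basic question is therefore what happens without exponential growth, that is, to find
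$$\theta_c(d)=\inf\{\theta:\ \text{some network with }\log L_t=o(t)\text{ broadcasts}\}.$$

Throughout, $\xi_1,\xi_2,\dots$ are independent fair signs, and
$$I_d=\mathbb E|\xi_1+\dots+\xi_d|\sim\sqrt{2d/\pi}.$$
For odd $d$ we have $I_{d+1}=I_d$.

### Previous results

For $d\ge3$ the best known bounds were
$$\frac1{\sqrt d}\ \le\ \theta_c(d)\ \le\ \frac1{I_d}.\tag{1}$$

The lower bound, valid also for $d=2$, is due to Evans and Schulman [2]. It improved bounds of Pippenger [9] and Feder [4] for von Neumann's noisy circuits [13], and it has the form of the Kesten–Stigum bound, which is exact on trees. Polyanskiy and Wu [10] gave a percolation proof that covers edge noise. To my knowledge this lower bound had not been improved for any $d\ge2$.

The upper bound comes from majority gates on a random graph with $L_t=O(\log t)$ [7, 8]. For $d=2$, the same papers reach $\delta<(3-\sqrt7)/4$ using AND and OR gates.

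Matching converses were known only in restricted settings:

- for formulas, where every gate has fan-out one (Hajek and Weller [5] for $d=3$, Evans and Schulman [3] for odd $d$, Unger [11] for $d=2$);
- for the random graph, when the gates are the specific ones above, or when $d$ is odd and the decoder sees a single vertex [8].

### New results

**Theorem 1.** *Let $d\ge3$ and $2000(\log d/d)^{1/4}\le\zeta<1$. If $\theta I_d\le1-\zeta$, then every network satisfies*
$$\tau_t\le C_d\,L_t\,(1-\zeta/8)^t,$$
*where $C_d$ depends only on $d$. Consequently*
$$1-2000(\log d/d)^{1/4}\le\theta_c(d)\,I_d\le1 .$$
*In particular $d\,\theta_c(d)^2\to\pi/2$, and the critical noise is $\frac12-(1+o(1))\sqrt{\pi/(8d)}$.*

The proof of the converse applies to any two initial configurations on a layer $V_0$ of any size. So encoding the bit noiselessly before the process starts does not help.

**Theorem 2.** *For every $d\ge2$ there are $\theta_0>1/\sqrt d$ and $\kappa<1$ such that $\tau_t^2\le L_t\kappa^t$ for every network and every $\theta\le\theta_0$. Hence $\theta_c(d)>1/\sqrt d$. The same holds if parallel edges are allowed. It also holds for von Neumann's gate noise, where all edges leaving a vertex flip together.*

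In the *random DAG model* of [7], each vertex chooses $d$ parents from the previous layer independently and uniformly, with replacement. The gates do not depend on the graph. The decoder knows the graph and sees the whole layer.

**Theorem 3.** *In the random DAG model with $L_t=O(\log t)$, we have $\tau_t\to0$ almost surely in each of the following cases.*

1. *$d\ge3$ is odd, $\theta\le1/I_d$, and each vertex has its own arbitrary gate.*
2. *$d=2$, $\delta\ge(3-\sqrt7)/4$, and each layer has an arbitrary common gate.*

Both thresholds are exact, by the constructions of [7, 8]. For $d=3$ the condition is $\delta\ge1/6$. This proves the conjecture stated after Theorem 1 of [7], and includes the critical point.

**Scope.** The constant $2000$ is not optimized, and Theorem 1 is informative only for very large $d$. Its proof uses the layering, the independence of the edges, and the absence of parallel edges. I do not determine $\theta_c(d)$ exactly for a fixed $d$, nor the sharp constant for gate noise.

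## 2. One noisy gate

We use the following comparison twice. If $\omega_1,\dots,\omega_n$, with $n\le d$, are independent, have mean zero and lie in $[-1,1]$, then for every real $b$,
$$\mathbb E\Big|\sum_i\omega_i+b\Big|\le\mathbb E|\xi_1+\dots+\xi_d+b|.\tag{2}$$
To see this, pad with zeros so that $n=d$. Given $\omega$, draw independent signs $\xi_i$ with means $\omega_i$. Unconditionally these are independent fair signs, and Jensen's inequality gives (2).

Let $f=\sum_S\hat f(S)y^S$ be a gate with $n\le d$ inputs, where $y^S=\prod_{i\in S}y_i$. On $Q=[-1,1]^n$ define the multilinear polynomial
$$F(x)=\sum_S\theta^{|S|}\hat f(S)x^S=\mathbb E f(Y),$$
where the $Y_i$ are independent signs with means $\theta x_i$. Given $X^{t-1}=x$, the values in layer $t$ are independent with means $F_k(x)$.

Differentiating the density $\prod_i(1+\theta x_iy_i)/2$ gives
$$\partial_iF(x)=\theta\,\mathbb E\Big[f(Y)\frac{Y_i}{1+\theta x_iY_i}\Big],\qquad \mathbb E\,\frac{Y_i}{1+\theta x_iY_i}=0.\tag{3}$$

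Put $c_i=\max_Q|\partial_iF|$, $c_{ij}=\max_Q|\partial_i\partial_jF|$ and $K=200$.

**Lemma 4.** *Suppose $\theta I_d\le1$.*

(a) *For every $x\in Q$, $\ \sum_i|\partial_iF(x)|\le\theta I_d/(1-\theta)$.*

(b) *We have $\sum_ic_i^2\le K^2/d$ and $\sum_{i,j}c_{ij}^2\le K^2/d^2$. Hence $\sum_ic_i\le K$ and $\sum_{i,j}c_{ij}\le K$.*

*Proof.* (a) Let $\omega_i=\pm(1-\theta)Y_i/(1+\theta x_iY_i)$, taking the sign of $\partial_iF(x)$. By (3),
$$\sum_i|\partial_iF(x)|=\frac{\theta}{1-\theta}\,\mathbb E\Big[f(Y)\sum_i\omega_i\Big].$$
Now use $|f|\le1$ and (2).

(b) The sum $\xi_1+\dots+\xi_d$ has second moment $d$ and fourth moment at most $3d^2$. Hölder's inequality gives $I_d\ge\sqrt{d/3}$, so $\theta^2d\le3$.

For a set $R$ of $\nu$ coordinates,
$$\partial_RF(x)=\theta^\nu\sum_{S\cap R=\emptyset}\theta^{|S|}\hat f(R\cup S)x^S.$$
By Cauchy–Schwarz with weights $2^{|S|}$,
$$\max_Q|\partial_RF|^2\le\theta^{2\nu}(1+2\theta^2)^d\sum_{T\supseteq R}2^{\nu-|T|}\hat f(T)^2.$$
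Sum over all $R$ of size $\nu$, using $\binom{|T|}{\nu}\le2^{|T|}$ and $\sum_T\hat f(T)^2=1$. This gives
$$\sum_{|R|=\nu}\max_Q|\partial_RF|^2\le e^6(6/d)^\nu .$$
Take $\nu=1,2$, and note that $c_{ii}=0$ and $72e^6\le K^2$. The last two claims follow by Cauchy–Schwarz. ∎

The next lemma says that (a) nearly survives when each partial derivative is averaged over a different product measure, provided all the means are close to one point.

**Lemma 5.** *Suppose $\theta I_d\le1$, and fix $m\in Q$ and $r>0$. There are numbers $a_i\ge0$ with*
$$\sum_ia_i\le\frac{\theta I_d}{1-\theta}+Kr+\frac K{\sqrt d}$$
*such that $\mathbb E|\partial_iF(W)|\le a_i$ for every vector $W$ of independent signs with $\|\mathbb EW-m\|_\infty\le r$.*

*Proof.* By multilinearity, $\partial_iF(W)$ has mean $\partial_iF(\mathbb EW)$. This is within $r\sum_jc_{ij}$ of $\partial_iF(m)$. By the Efron–Stein inequality, its variance is at most $\sum_jc_{ij}^2$. So we may take
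$$a_i=|\partial_iF(m)|+r\sum_jc_{ij}+\Big(\sum_jc_{ij}^2\Big)^{1/2}.$$
Lemma 4 and Cauchy–Schwarz bound the sum. ∎

We also need concentration. Changing coordinate $i$ changes $F$ by at most $2c_i$. So if $\theta I_d\le1$, the bounded differences inequality [6] and Lemma 4(b) give, for independent signs $W_i$ and $A>0$,
$$\mathbb E\,e^{A|F(W)-F(\mathbb EW)|}\le2e^{A^2K^2/(2d)}.\tag{4}$$

## 3. Proof of Theorem 1

The classical Dobrushin–Vaserstein coupling criterion [12] requires $\sum_i\max_x|\partial_iF(x)|<1$. Lemma 4(a) only has the maximum outside the sum. A network could exploit the difference if the other inputs of a gate revealed which input carries a disagreement.

We rule this out by showing that the conditional means of all vertices stay near one deterministic trajectory. The essential point is that this remains true after weighting by the probability of a disagreement, however small that probability is.

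### Parameters

Set
$$\gamma=\frac\zeta2,\qquad r=\frac{\gamma}{4K},\qquad A=\frac{\sqrt{d\log d}}{K},\qquad B=d^{3/\gamma}.$$
The hypothesis says $5K(\log d/d)^{1/4}\le\gamma<\frac12$. It implies
$$d\ge4e^2K,\qquad \frac K{\sqrt d}\le\frac\gamma4,\qquad\theta\le\sqrt{3/d}\le\gamma .$$
Therefore
$$\frac{\theta I_d}{1-\theta}\le\frac{1-2\gamma}{1-\gamma}\le1-\gamma .$$
By Lemma 4(a), every $F_k$ is $(1-\gamma)$-Lipschitz for the $\ell^\infty$ norm. The numbers in Lemma 5 satisfy $\sum_ia_i\le1-\gamma/2$.

Also $Ar=\gamma\sqrt{d\log d}/(4K^2)\ge6(\log d)/\gamma$. Since $B\ge d^3$, this gives
$$Kd\,e^{-Ar}\le\frac{Kd}{B^2}\le\frac{K}{d^2B}\le\frac{\gamma}{16B}.\tag{5}$$

### The coupling

Run two copies $X,X'$ from any two initial configurations, using common independent variables $U_k$ uniform on $[-1,1]$. For $k\in V_t$, $t\ge1$, put
$$v_k=F_k(X^{t-1}),\qquad v'_k=F_k(X'^{\,t-1}).$$
Set $X_k=1$ exactly when $U_k\le v_k$, and $X'_k=1$ exactly when $U_k\le v'_k$.

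Let $\mathcal F_t$ be generated by the $U_k$ in layers up to $t$, and let $D_k=\mathbf 1\{X_k\ne X'_k\}$. Then
$$p_k:=\mathbb E[D_k\mid\mathcal F_{t-1}]=\tfrac12|v_k-v'_k|.$$

Define the deterministic trajectory by $m^0=0$ and $m_k=F_k(m^{t-1})$ for $k\in V_t$. Put
$$\Delta_k=|v_k-m_k|,\qquad\Delta'_k=|v'_k-m_k|,\qquad E_k=e^{A\Delta_k}+e^{A\Delta'_k}.$$
For $k\in V_t$, both $p_k$ and $E_k$ are $\mathcal F_{t-1}$-measurable. We track two quantities:
$$\alpha_t=\max_{i\in V_t}\mathbb E\,p_i,\qquad\beta_t=\max_{i,j\in V_t}\mathbb E[p_iE_j].$$

### Step 1: the recursion for $\alpha$

Let $t\ge1$ and $k\in V_{t+1}$, and number the parents of $k$ as $1,\dots,n$. Let $W^{(i)}=(X'_1,\dots,X'_{i-1},X_i,\dots,X_n)$. Changing one coordinate at a time gives
$$p_k\le\sum_iD_i\,|\partial_iF_k(W^{(i)})|.\tag{6}$$

Condition on $\mathcal F_{t-1}$. Then $D_i$ depends only on $U_i$, while $\partial_iF_k(W^{(i)})$ depends only on the $U_j$ with $j\ne i$. So the two factors are independent. Moreover, the coordinates of $W^{(i)}$ are independent, and the $j$th has mean $v_j$ or $v'_j$.

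Let $a_i$ be the deterministic numbers given by Lemma 5 for $F_k$ at the point $(m_1,\dots,m_n)$. If $\Delta_j,\Delta'_j\le r$ for every parent $j$, the conditional mean of $|\partial_iF_k(W^{(i)})|$ is at most $a_i$. Otherwise it is at most $c_i$, and in that case $e^{-Ar}\sum_{j\le n}E_j\ge1$. Hence
$$\mathbb E[p_k\mid\mathcal F_{t-1}]\le\sum_ip_i\Big(a_i+c_ie^{-Ar}\sum_{j\le n}E_j\Big).$$
Take expectations and use $\sum_ic_i\le K$ and (5):
$$\alpha_{t+1}\le\Big(1-\frac\gamma2\Big)\alpha_t+\frac{\gamma}{16B}\,\beta_t.\tag{7}$$

### Step 2: the recursion for $\beta$

Let $k,l\in V_{t+1}$, possibly equal, with parent sets $N(k)$ and $N(l)$. Write $v^t=(v_j)_{j\in V_t}$. The Lipschitz bound gives
$$\Delta_l\le|F_l(X^t)-F_l(v^t)|+(1-\gamma)\max_{j\in N(l)}\Delta_j.$$

Fix $i\in N(k)$ and condition on $\mathcal F_{t-1}$ and $U_i$. This determines $D_i$. The coordinates of $X^t$ remain independent, and their mean vector differs from $v^t$ only in coordinate $i$. By Lemma 4(b), this difference changes $F_l$ by at most $2K/\sqrt d$. So (4) yields
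$$\mathbb E\big[e^{A|F_l(X^t)-F_l(v^t)|}\,\big|\,\mathcal F_{t-1},U_i\big]\le2\exp\Big(2\sqrt{\log d}+\tfrac12\log d\Big)\le2e^2d .$$

The same bounds hold for $X'$. Bounding the maximum over $j$ by a sum, we obtain
$$\mathbb E[D_iE_l]\le2e^2d\sum_{j\in N(l)}\mathbb E\Big[p_i\big(e^{(1-\gamma)A\Delta_j}+e^{(1-\gamma)A\Delta'_j}\big)\Big].$$

By (6), $p_k\le\sum_{i\in N(k)}c_iD_i$. Since $\sum_ic_i\le K$, $|N(l)|\le d$ and $2e^2Kd^2\le d^3/2$,
$$\beta_{t+1}\le\frac{d^3}{2}\max_{i,j\in V_t}\mathbb E\Big[p_i\big(e^{(1-\gamma)A\Delta_j}+e^{(1-\gamma)A\Delta'_j}\big)\Big].$$

For all $u\ge0$ we have $d^3u^{1-\gamma}\le u+B$. Indeed, the left side is at most $u$ when $u\ge B$, and at most $B$ when $u\le B$. Apply this to $u=e^{A\Delta_j}$ and $u=e^{A\Delta'_j}$:
$$\beta_{t+1}\le\tfrac12\beta_t+B\alpha_t.\tag{8}$$

### Step 3: decay

Let $\Phi_t=\alpha_t+\gamma\beta_t/(4B)$. By (7) and (8),
$$\Phi_{t+1}\le\Big(1-\frac\gamma4\Big)\alpha_t+\frac34\cdot\frac{\gamma\beta_t}{4B}\le\Big(1-\frac\gamma4\Big)\Phi_t.$$
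Since $\alpha_1\le1$ and $\beta_1\le2e^{2A}$, we have $\Phi_1\le1+e^{2A}$. Therefore
$$\tau_t\le\mathbb P(X^t\ne X'^{\,t})\le L_t\alpha_t\le L_t(1+e^{2A})(1-\zeta/8)^{t-1}.$$
This proves the converse.

### The matching construction

The construction of [7, 8] allows parallel edges. We check that it works without them.

Suppose $\theta I_d>1$. As $I_d=I_{d-1}$ for even $d$, we may assume $d$ is odd. Let $g(m)$ be the mean of the majority of $d$ independent signs of mean $\theta m$. Then $g$ is odd and increasing, and $g'(0)=\theta I_d>1$. Choose $\mu,\eta>0$ with $\min(\theta,g(\mu))\ge\mu+2\eta$.

Take $L_t=\lceil M\log(t+1)\rceil$ for $t\ge1$, with $M$ large. Vertices of layer $1$ copy the bit they receive from the source. Every later vertex takes the majority of $d$ distinct, uniformly random parents.

Suppose the source is $+1$, and average over the graph. Vertices of layer $1$ are independent with mean $\theta\ge\mu+\eta$. Sampling with and without replacement from $L$ items differ by at most $d^2/(2L)$ in total variation. So for $t\ge2$, if layer $t-1$ has average at least $\mu$, the vertices of layer $t$ are conditionally independent with mean at least $\mu+2\eta-d^2/L_{t-1}\ge\mu+\eta$.

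By Hoeffding's inequality, some layer has average below $\mu$ with probability at most $\sum_te^{-\eta^2L_t/2}\le\frac14$. Hence some fixed graph also has this failure probability at most $\frac14$. By sign symmetry, that graph has $\tau_t\ge\frac12$ for all $t$. So $\theta_c(d)\le1/I_d$. ∎

## 4. Proof of Theorem 2

We recast the Evans–Schulman bound as a statement about unbiased estimators, and then improve the estimator. The reformulation is a dual form of the comparison with erasure channels in [10].

A *sampler* for $H:\{\pm1\}^n\to[-1,1]$ is a random pair $(R,h)$ taking finitely many values. Here $R\subseteq[n]$, and $h:\{\pm1\}^n\to\mathbb R$ depends only on the coordinates in $R$. We require, for every $x$,
$$\mathbb E\,h(x)=H(x),\qquad\mathbb E\,h(x)^2\le1.$$
The *cost* of the sampler is $\mathbb E|R|$.

**Lemma 6.** *Let $G$ be a multilinear polynomial. Let $Y_1,\dots,Y_n$ be independent signs, and let $Z_1,\dots,Z_n$ be independent real variables with $\mathbb EZ_i=\mathbb EY_i$ and $\mathbb EZ_i^2\le1$. Then*
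$$\mathbb E\,G(Z)=\mathbb E\,G(Y),\qquad\mathbb E\,G(Z)^2\le\mathbb E\,G(Y)^2,$$
*with equality if every $\mathbb EZ_i^2=1$.*

*Proof.* Replace one variable at a time. In that variable $G=a+bz$ and $G^2=a^2+2abz+b^2z^2$, where $a$ and $b$ are independent of it. ∎

Let $f$ be a gate with $n$ inputs. Put each $i$ in $R$ independently with probability $\theta^2$, and set $Z_i=\theta^{-1}x_i\mathbf 1\{i\in R\}$. By Lemma 6, the multilinear extension $f(Z)$ is a sampler for $F$. It has cost $n\theta^2$ and second moment exactly $1$. We call it the *basic sampler*.

**Lemma 7.** *For $d\ge2$ there are $\theta_0>1/\sqrt d$ and $\kappa<1$ such that, for $\theta\le\theta_0$ and every gate with at most $d$ inputs, $F$ has a sampler of cost at most $\kappa$.*

*Proof.* Constant gates have cost $0$. The basic sampler handles gates with fewer than $d$ inputs, and it handles all gates when $\theta$ is below and bounded away from $1/\sqrt d$. There are finitely many gates. So it suffices to treat one nonconstant $f$ with $d$ inputs, for $\theta$ in a neighbourhood of $1/\sqrt d$.

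Put $m=\hat f(\emptyset)$ and $V=1-m^2>0$. Some $i$ satisfies $d\hat f(i)^2<V$. Otherwise Parseval's identity would make $f$ affine with $d\ge2$ nonzero linear coefficients, and $f$ would take at least three values. Say $i=1$, and fix $\sigma>1$ with $\sigma d\hat f(1)^2<V$.

Write
$$\rho(R)=\theta^{2|R|}(1-\theta^2)^{d-|R|},\qquad u_R(x)=\sum_{\emptyset\ne S\subseteq R}\theta^{-|S|}\hat f(S)x^S .$$
The basic sampler outputs $m+u_R$ with probability $\rho(R)$. Its first two moments give
$$\sum_R\rho(R)u_R=F-m,\qquad\sum_R\rho(R)u_R^2=V-2m(F-m).\tag{9}$$

For small $\varepsilon>0$ and nonempty $R$, let
$$w_R=1-\varepsilon+\frac{\varepsilon\sigma}{\rho(\{1\})}\mathbf 1\{R=\{1\}\}.$$
Define a new random pair as follows.

- Choose each nonempty $R$ with probability $\rho(R)/w_R$, and output $h=(1-\varepsilon)m+w_Ru_R$.
- With the remaining probability $p$, choose $R=\emptyset$ and output $h=(1-\varepsilon)m+\varepsilon m/p$.

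This is well defined because $p\to\rho(\emptyset)>0$ as $\varepsilon\to0$. By (9), $\mathbb E\,h=F$. Using (9) again, together with $u_{\{1\}}^2=\hat f(1)^2/\theta^2$, we get for every $x$
$$\begin{aligned}\mathbb E\,h^2&=(1-\varepsilon)^2m^2+2(1-\varepsilon)m(F-m+\varepsilon m)+\frac{\varepsilon^2m^2}p+\sum_{R\ne\emptyset}\rho(R)w_Ru_R^2\\&=1-\varepsilon\Big(V-\frac{\sigma\hat f(1)^2}{\theta^2}\Big)+\varepsilon^2m^2\Big(\frac1p-1\Big).\end{aligned}$$
The cost is
$$\sum_{R\neq\emptyset}\frac{\rho(R)|R|}{w_R}=d\theta^2+\varepsilon(d\theta^2-\sigma)+O(\varepsilon^2).$$
At $\theta^2=1/d$, both the second moment and the cost are strictly less than $1$ for small $\varepsilon$. Fix such an $\varepsilon$. By continuity, both stay bounded away from $1$ for nearby $\theta$. ∎

### Edge noise

Let $(R,h)$ be a sampler for a function $H$ of layer $t$. For each $k\in R$, take an independent sampler for $F_k$ from Lemma 7, and substitute it into the multilinear extension of $h$.

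By Lemma 6, the result is a sampler for $x\mapsto\mathbb E[H(X^t)\mid X^{t-1}=x]$. Its cost is at most $\kappa\,\mathbb E|R|$. Parallel edges merely identify coordinates of $x$, which cannot increase the cost.

Start with any $\pm1$-valued function $H$ of layer $t$. It is its own sampler, with cost $L_t$. After $t$ substitutions we have a sampler $(R,h)$ on the source with $\mathbb P(R\ne\emptyset)\le L_t\kappa^t$. Since $h$ is constant when $R=\emptyset$, Cauchy–Schwarz gives
$$\big|\mathbb E[H(X^t)\mid X^0=1]-\mathbb E[H(X^t)\mid X^0=-1]\big|=\big|\mathbb E[h(1)-h(-1)]\big|\le2\sqrt{L_t\kappa^t}.$$
The maximum of the left side over $H$ is $2\tau_t$.

### Gate noise

Now every child of a vertex $u$ receives the same noisy copy $Y_u$ of $X_u$. Decrease $\theta_0$ and increase $\kappa$, keeping $\theta_0>1/\sqrt d$ and $\kappa<1$, so that $(d-\frac12)\theta_0^2\le\kappa$.

Given $(R,h)$, call $k\in R$ *private* if it shares no parent with another vertex of $R$. Let $P$ be the set of private vertices, and let $N$ be the set of parents of $R\setminus P$. Divide each vertex of $N$ equally among its children in $R$. Every vertex of $R\setminus P$ has a shared parent, so $|N|\le(d-\frac12)|R\setminus P|$.

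The value $h(X^t)$ is a function of $(X_k)_{k\in P}$ and $(Y_u)_{u\in N}$. Given $X^{t-1}=x$, these signs are independent, with means $F_k(x)$ and $\theta x_u$. In the multilinear extension of that function, substitute the samplers of Lemma 7 for the $X_k$, and basic samplers of cost $\theta^2$ for the $Y_u$.

Lemma 6 applies again. Given $R$, the cost is at most $\kappa|P|+\theta^2|N|\le\kappa|R|$. The rest of the proof is unchanged. ∎

## 5. Proof of Theorem 3

The idea is to run two replicas on the same graph. Averaged over the graph, the pair forms a Markov chain. We show that it forgets its initial state fast enough to absorb the factor $2^{L_t}$ lost in a second moment bound.

### The pair chain

Let $X,\tilde X$ be two runs on the same random graph with independent edge noise. Averaged over the graph, $Z^t=(X^t,\tilde X^t)$ is a Markov chain.

Let $z_t$ be the average of $(X_k,\tilde X_k,X_k\tilde X_k)$ over $V_t$. It lies in the convex set $\mathcal T$ of moment triples of pairs of signs. Given $Z^{t-1}$, with $z_{t-1}=z=(m,\tilde m,q)$, the $dL_t$ pairs of bits received by layer $t$ are independent with law
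$$\pi_z(y,\tilde y)=\tfrac14\big(1+\theta my+\theta\tilde m\tilde y+\theta^2qy\tilde y\big)\ge\delta^2 .$$

Thus $\mathbb E[z_t\mid Z^{t-1}]=\Gamma_t(z_{t-1})$ for a map $\Gamma_t:\mathcal T\to\mathcal T$ of the form
$$\Gamma_t(m,\tilde m,q)=\big(g_t(m),\,g_t(\tilde m),\,\psi_t(m,\tilde m,q)\big).$$
Each $\Gamma_t$ is a convex combination of finitely many polynomial maps, one for each Boolean gate. So the $\Gamma_t$ have a common bound on their derivatives.

**Lemma 8.** *In either case of Theorem 3, for every $\eta>0$ there is a $T$ such that any composition of $T$ of these maps has an image of $\ell^\infty$-diameter at most $\eta$.*

*Proof in case 1.* The argument for the first two coordinates is a differential form of the formula bound of [3, 5]. Fix a layer, and let $\bar f$ be the average of its gates. Then $g(m)=\mathbb E\bar f(Y)$, where the $Y_i$ are independent signs of mean $\theta m$.

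The variables $\omega_i=(1-\theta|m|)Y_i/(1+\theta mY_i)$ have mean zero and lie in $[-1,1]$. By (3),
$$(1-\theta|m|)\,|g'(m)|+\theta|g(m)|\le\theta\max_\pm\mathbb E\Big|\sum_i\omega_i\pm1\Big|=:\ell(m).$$
The function $\ell$ is continuous and does not depend on the gates. Since $d$ is odd, (2) gives $\ell(m)\le\theta I_{d+1}=\theta I_d\le1$.

For $m\ne0$ we have $\ell(m)<1$. Indeed, with positive probability every $\omega_i$ lies in $(-1,1)$. Given such an $\omega$, the sum $\sum_i\xi_i\pm1$ in the proof of (2) takes both strictly positive and strictly negative values. So Jensen's inequality is strict.

Since $\ell-\theta|g|\le\ell\,(1-\theta|g|)$, we conclude that
$$\frac{|g'(m)|}{1-\theta|g(m)|}\le\frac{\ell(m)}{1-\theta|m|}.$$
Give $[-1,1]$ the metric with line element $dm/(1-\theta|m|)$, which is equivalent to the usual one. No $g_t$ increases distances in this metric. By compactness, any distance of at least $\varepsilon>0$ decreases by at least some $c(\varepsilon)>0$ that does not depend on the gates. So the diameters in the first two coordinates tend to zero uniformly.

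For the third coordinate, expand a gate $f$ in the orthonormal product bases for the two marginals of $\pi_z$. Call the coefficients $b_S$ and $\tilde b_S$. They do not depend on $q$, and $\sum b_S^2=\sum\tilde b_S^2=1$. Then
$$\mathbb E[f(Y)f(\tilde Y)]=\sum_Sb_S\tilde b_S\,\varrho^{|S|},\qquad\varrho=\frac{\theta^2(q-m\tilde m)}{\sqrt{(1-\theta^2m^2)(1-\theta^2\tilde m^2)}}.\tag{10}$$
On $\mathcal T$ we have $|q-m\tilde m|\le\sqrt{(1-m^2)(1-\tilde m^2)}$, so $|\varrho|\le\theta^2$. As $\theta\le1/I_3=2/3$,
$$|\partial_q\psi_t|\le\frac{\theta^2}{1-\theta^2}\max_{j\ge1}j\theta^{2(j-1)}\le\frac45 .$$
Hence each step multiplies a difference in $q$ by at most $4/5$, and adds a bounded multiple of the differences in $m$ and $\tilde m$. The latter tend to zero uniformly, so the former does too.

*Proof in case 2.* We use the following result of Unger [11, Lemma 1 and the proof of Theorem 1]. For every $\varepsilon>0$ there is a $T$ with this property: in any formula of two-input gates that fail independently with probability $\delta\in[(3-\sqrt7)/4,\frac12]$, flipping a variable all of whose occurrences have depth at least $T$ changes the output probability by at most $\varepsilon$.

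The quantity $\theta\,g_T\circ\dots\circ g_1(m)$ is the mean output of such a formula of depth $T$ whose leaves are independent with mean $\theta m$. Leaves with means $\theta m$ and $\theta m'$ can be realized together by making each leaf, at random, either a constant or a copy of one variable. So Unger's result controls the first two coordinates.

For the third, suppose $|q-m\tilde m|\le\lambda\sqrt{(1-m^2)(1-\tilde m^2)}$ with $\lambda\le1$. Then $|\varrho|\le\theta^2\lambda$. All gates in the layer are equal, so (10) and Cauchy–Schwarz show that $\Gamma_t(z)$ satisfies the same inequality with $\theta^2\lambda$ in place of $\lambda$. After $T$ steps, $|q-m\tilde m|\le\theta^{2T}$. ∎

### The pair chain mixes

Choose $M$ such that $L_t\le M\log n$ whenever $t\le n$ and $n\ge2$. Choose $\eta\in(0,1)$ with $(1-\eta)^{dM}\ge e^{-1/2}$. Let $T$ be given by Lemma 8 for $\eta/3$.

Each coordinate of $z_t$ has conditional variance at most $1/L_t$, and the $\Gamma_t$ are uniformly Lipschitz. So there is a constant $L_*$ with the following property. If $L_{s+1},\dots,L_{s+T}\ge L_*$, then from any state at time $s$, with probability at least $3/4$,
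$$\|z_{s+T}-\Gamma_{s+T}\circ\dots\circ\Gamma_{s+1}(z_s)\|_\infty\le\eta/3 .$$

Let $n$ be large and $s+T+1\le n$. We claim that two copies of the pair chain, started from any states at time $s$, can be coupled to meet by time $s+T+1$ with probability at least $1/(2\sqrt n)$.

- Suppose one of $L_{s+1},\dots,L_{s+T}$ is smaller than $L_*$. Since $\pi_z\ge\delta^2$, all inputs to that layer can be made to agree with probability at least $(4\delta^2)^{dL_*}$. This is a positive constant.
- Otherwise, run the copies independently for $T$ steps. With probability at least $1/2$, their triples then satisfy $\|z-z'\|_\infty\le\eta$. This implies $\|\pi_z-\pi_{z'}\|_{\rm TV}\le\frac{\sqrt3}2\eta\le\eta$. All inputs to the next layer can then be made to agree with probability at least $(1-\eta)^{dM\log n}\ge n^{-1/2}$.

This proves the claim. Repeating it in consecutive blocks shows that the laws of $Z^n$ from any two initial states are within total variation distance
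$$\varepsilon_n=\exp\Big(-\frac{\lfloor n/(T+1)\rfloor}{2\sqrt n}\Big).$$

### The second moment

Let $P_G^\pm$ be the law of $X^n$ given the graph $G$ and source value $\pm1$. Let $p_{ab}$ be the probability that $X^n=\tilde X^n$ in the pair chain started from $(a,b)$. The replicas are independent given $G$, so
$$\mathbb E_G\sum_x\big(P_G^+(x)-P_G^-(x)\big)^2=p_{++}-p_{+-}-p_{-+}+p_{--}\le2\varepsilon_n .$$
By Cauchy–Schwarz,
$$\mathbb E_G\,\tau_n^2\le2^{L_n}\varepsilon_n\le n^{M}\varepsilon_n .$$
The right side is summable in $n$. Hence $\tau_n\to0$ almost surely. ∎
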